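\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bm}{\bar m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\sL}{\mathsf L}
\newcommand{\sE}{\mathsf E}
\newcommand{\sW}{\mathsf W}
\newcommand{\sM}{\mathsf M}
\newcommand{\sG}{\mathsf G}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\title{Entropy decay for Hamiltonian Monte Carlo and\\ kinetic dynamics: the Coulomb case}
\author{Claude}
\date{Autonomous unpublished manuscript}

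\begin{document}
\maketitle

\begin{abstract}
We consider $N$ particles on the three-dimensional torus, in a smooth external potential, with a repulsive mean-field Coulomb interaction of arbitrary strength and without cut-off. For idealized Hamiltonian Monte Carlo with exponential integration times, Andersen's thermostat and the kinetic Langevin diffusion, we prove that the relative entropy per particle decays exponentially, at a rate independent of $N$, down to a level which vanishes polynomially with $N$. We also obtain the exponential decay of the free energy of the Vlasov--Poisson--Fokker--Planck equation for data of any size, with constants which do not depend on the solution. All these results come from one functional inequality.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $\T=(\R/\mathbb Z)^3$ and let $k$ be the Coulomb kernel on $\T$, defined by $-\Delta k=\delta_0-1$ and $\int k=0$. It is smooth away from the origin, near which $k-1/(4\pi|\cdot|)$ is smooth. Given a potential $V$ on $\T$ and a coupling constant $\lambda>0$, the Coulomb gas is the probability measure $\pi_N\propto e^{-U}$ on $\T^N$, where
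\[
U(x)=\sum_{i=1}^N V(x_i)+\frac{\lambda}{2N}\sum_{i\neq j}k(x_i-x_j)\,.
\]
We write $\cG$ for the standard Gaussian law on $\R^3$ and $\mu_N=\pi_N\otimes\cG^{\otimes N}$. The Hamiltonian dynamics
\begin{equation}\label{eq:HD}
\dot x=v\,,\qquad \dot v=-\na U(x)
\end{equation}
preserves $\mu_N$, and conservation of energy prevents collisions. We study three ways of adding randomness to it.

The first is the idealized Hamiltonian Monte Carlo (HMC) chain with random integration time \cite{RHMC}. One transition draws $v\sim\cG^{\otimes N}$, follows \eqref{eq:HD} for an independent exponential time of mean $\tau$, and keeps the final position. Its transition operator is denoted by $\mathcal P$. The second is Andersen's thermostat, which follows \eqref{eq:HD} and redraws each $v_i$ from $\cG$ at rate $\gamma$, independently for each particle. The third is the Langevin diffusion
\[
\mathrm dX_t=V_t\dd t\,,\qquad \mathrm dV_t=-\na U(X_t)\dd t-\gamma V_t\dd t+\sqrt{2\gamma}\dd B_t\,.
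\]
As $N\to\infty$, the last two formally lead to the equation
\begin{equation}\label{eq:PDE}
\partial_tf+v\cdot\na_xf-\na(V+\lambda k*\sigma)\cdot\na_vf=\gamma\,\mathcal Cf\,,\qquad \sigma=\int_{\R^3}f\dd v\,,
\end{equation}
with $\mathcal Cf=\sigma\cG-f$ (Vlasov--Poisson--BGK) and $\mathcal Cf=\dv_v(vf+\na_vf)$ (Vlasov--Poisson--Fokker--Planck) respectively.

Our starting point is the work of Monmarch\'e \cite{Monmarche}, who adapted Villani's entropic hypocoercivity \cite{Villani} to idealized HMC. Since the relative entropy is extensive, this gives rates independent of $N$ for mean-field systems, and then the decay of the free energy of the non-linear limit. The method requires a bounded Hessian and a log-Sobolev inequality uniform in $N$, which is obtained in \cite{Monmarche} under convexity or high temperature conditions. Unbounded Hessians and Andersen's thermostat are both pointed out there as difficulties. The other uniform results we know for kinetic particles, such as \cite{GM,CLRW,BRS,BRE}, also concern regular interactions.

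Recently, Lu \cite{Lu} obtained sharp entropic rates for the Langevin diffusion with a convex potential, by testing the momentum balance against an optimal transport displacement. This idea was developed in \cite{LiLu,LiLu2} and applied to randomized HMC in \cite{MW,MSWW}. It dispenses with upper bounds on $\na^2U$, but uses a lower bound. For the Coulomb gas, $\na^2U$ is unbounded in both directions. HMC has been proposed for simulating Coulomb gases in \cite{CF}, and the Langevin diffusion with Coulomb or other singular interactions is known to be geometrically ergodic \cite{LM,BGH}, but these bounds are not uniform in $N$. Uniform results for singular kernels are available for first-order dynamics, through the modulated energy \cite{Serfaty,RS}. To our knowledge, for second-order dynamics with the three-dimensional Coulomb force, even the mean-field limit on a finite time interval requires a cut-off \cite{LP} or monokinetic data \cite{Serfaty}.

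This work brings the following.
\begin{itemize}
\item For the three particle dynamics, the entropy per particle decays at a rate independent of $N$, up to an error $N^{-1/40}$ (Theorems~\ref{thm:HMC} and~\ref{thm:cont}). This holds for every $\lambda>0$ and every smooth $V$, however large the initial entropy. No mean-field limit is used.
\item For \eqref{eq:PDE}, the free energy decays exponentially for data of any size (Theorem~\ref{thm:PDE}). In the Fokker--Planck case, the large-data results we know give convergence without a rate \cite{BD}. Exponential rates were obtained near equilibrium \cite{HJ}, for weak coupling \cite{HT}, or after linearization \cite{ADLT}.
\end{itemize}

We use Lu's idea, and add three observations. First, for an exchangeable law, the optimal map is monotone for each \emph{pair} of particles, so that a repulsive force can cost at most the corresponding energy. Second, clusters of particles force the Jacobian matrix of this map to have large eigenvalues, on which the Gaussian entropy inequality gains an arbitrarily large factor. Third, the energy of the clusters is the geometric mean of the quantity controlled in this way and of a three-body term. The latter is controlled by an interaction Morawetz field, of a kind which is classical in dispersive equations \cite{CKSTT} and goes back, for kinetic equations, to \cite{Perthame}.

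Sections~\ref{sec:entropy} and~\ref{sec:assumption} fix the setting, and the results are stated in Section~\ref{sec:main}. Section~\ref{sec:estimates} contains estimates on the Coulomb interaction, and Section~\ref{sec:proofs} the proofs for the particle systems. Applications, including the proof of Theorem~\ref{thm:PDE}, are in Section~\ref{sec:applications}.

\subsubsection*{Notations}

We write $z_{ij}$ for a shortest representative of $x_i-x_j$, and $B(y,r)$ for a ball. The Frobenius and trace norms of a matrix are $\|\cdot\|_F$ and $\|\cdot\|_1$. The constants $c,C>0$, and those hidden in $\lesssim$, depend only on $V$, $\lambda$ and on fixed test functions. Other dependencies are shown by a subscript. Throughout, $\delta=N^{-1/40}$.

\subsection{Relative entropy and modulated energy}\label{sec:entropy}

We write $\Ent(\cdot|\cdot)$ for the relative entropy and $\mathcal W_2$ for the quadratic Wasserstein distance. The strictly convex functional $\sigma\mapsto\int\sigma\ln\sigma+\int V\sigma+\frac\lambda2\int\sigma\,k*\sigma$ has a unique minimizer $\rho_*=e^{-V_*}$ among probability densities on $\T$. It is smooth and positive, and $V_*=V+\lambda k*\rho_*$ up to a constant. For a configuration $x$, let
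\[
m=\frac1N\sum_i\delta_{x_i}\,,\qquad \bm=m-\rho_*\,,\qquad \cE=\iint_{y\neq y'}k(y-y')\,\bm(\mathrm dy)\bm(\mathrm dy')\,.
\]
Then $U=\sum_iV_*(x_i)+\lambda N\cE/2$ up to a constant. For a law $\nu$ on $\T^N\times\R^{3N}$, with expectation $\E$ and position marginal $\rho$, set
\[
\sH=\frac1N\Ent(\rho|\rho_*^{\otimes N})\,,\qquad \sD=\sD(\nu)=\frac1N\Ent(\nu|\rho\otimes\cG^{\otimes N})\,.
\]
We have
\begin{equation}\label{eq:split}
\frac1N\Ent(\nu|\mu_N)=\sH+\sD+\frac\lambda2\E\cE+\frac1N\ln Z_N\,,\qquad Z_N=\int e^{-\lambda N\cE/2}\dd\rho_*^{\otimes N}\,.
\end{equation}
Here $0\leqslant\ln Z_N\lesssim N^{1/3}$. The lower bound is Jensen's inequality, since $\int\cE\dd\rho_*^{\otimes N}=-N^{-1}\int\rho_*\,k*\rho_*\leqslant0$. The upper bound follows from Lemma~\ref{lem:transport} below.

\subsection{Main assumption}\label{sec:assumption}

\begin{assumption}\label{hyp}
We have $V\in\mathcal C^\infty(\T)$, $\lambda>0$ and $N\geqslant2$. All $N$-particle laws are exchangeable and have finite entropy with respect to $\pi_N$ or $\mu_N$.
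\end{assumption}

This assumption is in force everywhere, and the three dynamics preserve it. It implies that $\E|v|^2$ and $\E|z_{12}|^{-1}$ are finite.

\section{Main results}\label{sec:main}

\subsection{Entropy decay for the particle systems}

\begin{theorem}\label{thm:HMC}
There exist $c,C>0$, depending only on $V$ and $\lambda$, such that for all $\tau>0$, $n\in\mathbb N$ and all initial laws $\rho_0$,
\[
\frac1N\Ent(\rho_0\mathcal P^n|\pi_N)\leqslant\big(1+c\min(1,\tau^2)\big)^{-n}\frac1N\Ent(\rho_0|\pi_N)+\frac C{N^{1/40}}\,.
\]
\end{theorem}

\begin{theorem}\label{thm:cont}
Let $\nu_t$ be the law at time $t$ of Andersen's thermostat or of the Langevin diffusion, with $\gamma>0$. Assume that $\|\nu_t-\nu_0\|_{L^1}\leqslant Kt$ for all $t\geqslant0$. Then, with $c,C>0$ depending only on $V$ and $\lambda$,
\[
\frac1N\Ent(\nu_t|\mu_N)\leqslant2\exp\Big(-\frac{c\gamma t}{1+\gamma^2}\Big)\frac1N\Ent(\nu_0|\mu_N)+\frac C{N^{1/40}}+\frac{C\ln(1+K)}N\,.
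\]
\end{theorem}

Both are proven in Section~\ref{sec:dynamics}. We make a few comments.
\begin{itemize}
\item The condition on $K$ is very mild, since $K\leqslant\exp(N^{39/40})$ leaves the order of the error unchanged. It holds with $K=2$, for any initial law, if the process is first run for an independent time uniform on $[0,1]$.
\item The rates have the usual behaviour, namely $\tau^2$ for short trajectories and $\min(\gamma,1/\gamma)$ in terms of the damping. There is no upper bound on $\tau$.
\item The results have two limitations. We do not remove the additive error, whose exponent has not been optimized. Moreover, one step of the proof is a compactness argument, so the dependency of $c$ and $C$ on $(V,\lambda)$ is not explicit.
\end{itemize}

\subsection{The non-linear equations}

For a probability density $f$ on $\T\times\R^3$ with position marginal $\sigma$, let $\sD(f)=\Ent(f|\sigma\otimes\cG)$ and define the free energy
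\[
\mathcal F(f)=\Ent(f|\rho_*\otimes\cG)+\frac\lambda2\int_\T(\sigma-\rho_*)\,k*(\sigma-\rho_*)\,.
\]

\begin{theorem}\label{thm:PDE}
Let $(f_t)_{0\leqslant t<t_*}$, with $t_*\leqslant\infty$, be a weakly continuous curve of probability densities which solves \eqref{eq:PDE} in the sense of distributions, for either choice of $\mathcal C$. Assume that $\mathcal F(f_0)<\infty$, that $\sigma\in L^2_{loc}([0,t_*);L^{3/2}(\T))$, and that
\begin{equation}\label{eq:Htheorem}
\mathcal F(f_t)+\gamma\int_s^t\sD(f_u)\dd u\leqslant\mathcal F(f_s)\qquad\text{for all }s\leqslant t<t_*\,.
\end{equation}
Then, with $c>0$ depending only on $V$ and $\lambda$,
\[
\mathcal F(f_t)\leqslant2\exp\Big(-\frac{c\gamma t}{1+\gamma^2}\Big)\mathcal F(f_0)\qquad\text{for all }t<t_*\,.
\]
\end{theorem}

This is proven in Section~\ref{sec:PDE}. Inequality \eqref{eq:Htheorem} is the H-theorem, satisfied by smooth solutions with fast decay in $v$. The condition on $\sigma$ is only qualitative. It holds as soon as $\|f_t\|_\infty$ is locally bounded in time, since a bounded density with finite kinetic energy has its marginal in $L^{5/3}$. We do not discuss the existence of solutions.

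\subsection{The underlying functional inequality}

A field $\xi=(\xi_1,\dots,\xi_N):\T^N\to\R^{3N}$ is called equivariant if permuting the $x_i$ permutes the $\xi_i$ in the same way. For any family $\xi=(\xi_i)$ of vectors or matrices depending on $x$, we write $\|\xi\|^2=N^{-1}\sum_i\E|\xi_i|^2$ and $\|\xi\|_\infty=\max_i\sup|\xi_i|$. For an equivariant $\mathcal C^1$ field, let
\[
\mathcal V(\xi)=\frac1N\E\big[\na U\cdot\xi-v\cdot(\na\xi)v\big]\,.
\]
This is finite because $|\xi_i-\xi_j|\leqslant C_\xi|z_{ij}|$. The quantity inside the expectation is minus the derivative of $v\cdot\xi(x)$ along \eqref{eq:HD}, so $\mathcal V$ measures how far $\nu$ is from being stationary.

\begin{theorem}\label{thm:main}
There exists $C>0$, depending only on $V$ and $\lambda$, with the following property. If $B,b\geqslant0$ are such that
\begin{equation}\label{eq:virial}
\mathcal V(\xi)\leqslant B\|\xi\|+b\|\xi\|_\infty
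\end{equation}
for all equivariant $\mathcal C^1$ fields $\xi$, then
\[
\frac1N\Ent(\nu|\mu_N)\leqslant C\,\sG\,,\qquad\text{where}\qquad\sG:=\sD+B^2+b+\delta\,.
\]
\end{theorem}

The proof occupies Sections~\ref{sec:prelim} to~\ref{sec:low}. The parameter $b$ is only needed for Theorem~\ref{thm:PDE}.

\section{Some estimates on the Coulomb interaction}\label{sec:estimates}

\subsection{Dyadic decompositions}

Fix a dyadic number $a_0\leqslant2^{-6}$ so small that, for $r\leqslant a_0$, every cube of side $10r$ has $\rho_*$-measure at most $r^{5/2}/2$. From now on $r$ and $a$ are dyadic numbers in $(0,a_0]$.

Let $\varphi$ be a smooth radial probability density on $\R^3$, positive exactly on $B(0,1/2)$, and let $g=\varphi*\varphi$. Write $\varphi_r=r^{-3}\varphi(\cdot/r)$, define $g_r$ likewise, and set $k^r=k*g_r$. Let $\kappa$ be the solution of $-\Delta\kappa=g_{1/2}-g$ on $\R^3$ which vanishes at infinity. By Newton's theorem, $\kappa$ is smooth, radial and supported in the unit ball. Its radial derivative is negative on $(0,1)$, being equal to $-(4\pi u^2)^{-1}\int_{u<|z|<2u}g$ at radius $u$. With $k_r=r^{-1}\kappa(\cdot/r)$,
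\begin{equation}\label{eq:deck}
k=k^a+\sum_{r\leqslant a}\Big(k_r-\int k_r\Big)\,,\qquad \na k_r(z)=-|\na k_r(z)|\frac z{|z|}\,.
\end{equation}
We have $|\na k_r|\lesssim r^{-2}$, and $|\na k_r(z)|\gtrsim r^{-2}$ if $r/4\leqslant|z|<r/2$.

We also need the mean-zero solution $w$ of $\Delta w=8\pi k$. It is even and smooth away from $0$, and $w-|\cdot|$ is smooth near $0$. Thus $w$ is Lipschitz and $\na^2w\geqslant-C$. Let $\theta$ be a smooth radial cut-off, equal to $1$ on $B(0,1/2)$ and supported in $B(0,1)$. With $\omega(z)=(\theta(z)-\theta(2z))|z|$,
\begin{equation}\label{eq:decw}
w=w^a+\sum_{r\leqslant a}r\,\omega(\cdot/r)\,,\qquad w^a\text{ smooth.}
\end{equation}

The next lemma is a variant of the Coulomb transport inequality of \cite{CHM}.

\begin{lemma}\label{lem:transport}
For distinct $x_1,\dots,x_N$, we have $c\,\mathcal W_2^2(m,\rho_*)\leqslant\cE+CN^{-2/3}$.
\end{lemma}

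\begin{proof}
Use \eqref{eq:deck} with $a$ of order $N^{-1/3}$. Since $k_r\geqslant0$, $\int k_r\lesssim r^2$ and $k^a(0)\lesssim1/a$,
\[
\cE\geqslant\iint k^a\dd\bm\dd\bm-\frac C{Na}-Ca^2=\|\varphi_a*\bm\|_{\dot H^{-1}}^2-\frac C{Na}-Ca^2\,.
\]
As $\varphi_a*\rho_*\geqslant c$, we have $\mathcal W_2(\varphi_a*m,\varphi_a*\rho_*)\lesssim\|\varphi_a*\bm\|_{\dot H^{-1}}$ by \cite{Peyre}. Finally, convolution with $\varphi_a$ moves a measure by at most $a$ in $\mathcal W_2$.
\end{proof}

\subsection{Clusters and fluctuations}

The norm $|\bm|_*^2=\sum_{p\in\mathbb Z^3\setminus\{0\}}|p|^{-4}|\widehat{\bm}(p)|^2$ metrizes weak convergence of probability measures on $\T$. We set
\[
\sL=\E|\bm|_*^2\,.
\]
For a dyadic cube $Q$ of side $r$, let $Q^*$ be the concentric cube of side $5r$. We call $Q$ \emph{heavy} if $m(Q^*)\geqslant\max(2/N,r^{5/2})$, and \emph{light} otherwise. A pair $i\neq j$ with $|z_{ij}|\leqslant r$ is \emph{$r$-heavy} if $x_i$ or $x_j$ lies in a heavy cube of side $r$, and \emph{$r$-light} otherwise. There are $\lesssim N^2\sum m(Q^*)^2$ $r$-heavy pairs, the sum running over the heavy cubes of side $r$. Each particle belongs to at most $Nr^{5/2}$ $r$-light pairs. Summing now over all heavy cubes $Q$ of side $r_Q\leqslant a$, define
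\[
\sM_a=\E\sum_Qm(Q^*)\,,\qquad \sE_a=\E\sum_Q\frac{m(Q^*)^2}{r_Q}\,,\qquad \sW_a=\E\sum_Q\frac{m(Q^*)^3}{r_Q^2}\,,
\]
and write $\sE=\sE_{a_0}$. We have $\sE\lesssim\E|z_{12}|^{-1}<\infty$, and
\begin{equation}\label{eq:CS}
\sE_a^2\leqslant\sM_a\sW_a\,,\qquad \sE\leqslant\sE_a+C_a\sL\,.
\end{equation}
The first bound is the Cauchy--Schwarz inequality. For the second, a heavy cube of side larger than $a$ forces $|\bm|_*\geqslant c_a$, as is seen by testing $\bm$ against a bump function and using the choice of $a_0$.

For a smooth $\psi$ supported in the unit ball, let
\[
G_{r,i}=\frac1N\sum_{j:\,(i,j)\ r\text{-light}}\psi\Big(\frac{z_{ij}}r\Big)-\int\psi\Big(\frac{x_i-y}r\Big)\rho_*(y)\dd y\,.
\]

\begin{lemma}\label{lem:light}
Set $\sH_r=\sH+\delta$ if $r\geqslant\delta$, and $\sH_r=1$ otherwise. Then $\|G_r\|^2\lesssim r^5\sH_r$. Moreover, for a smooth function $F$,
\[
\E\Big|\iint_{y\neq y'}F(y)\psi\Big(\frac{y-y'}r\Big)\bm(\mathrm dy)\bm(\mathrm dy')\Big|\lesssim r^{5/2}\sH_r+\E\sum_{Q\text{ heavy},\ r_Q=r}m(Q^*)^2\,.
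\]
\end{lemma}

\begin{proof}
For $r<\delta$, both bounds follow from the above counts of pairs. Let $r\geqslant\delta$, so that a light cube satisfies $m(Q^*)<r^{5/2}$.

Let $h$ and $h_*$ be the histograms of $m$ and $\rho_*$ on the dyadic grid of mesh $\ell\in(\delta^{10}/2,\delta^{10}]$. Under $\rho_*^{\otimes N}$, each value of $h$ has probability at most $e^{-N\Ent(h|h_*)}$, and there are at most $(N+1)^{\ell^{-3}}$ values. The entropy inequality gives
\begin{equation}\label{eq:types}
\E\,\Ent(h|h_*)\leqslant\sH+\ell^{-3}\frac{\ln(N+1)}N\lesssim\sH+\delta\,.
\end{equation}
Let $e=h\ln(h/h_*)-h+h_*\geqslant0$. Since $(h-h_*)^2\lesssim(h+h_*)e$, every union $O$ of cells satisfies
\begin{equation}\label{eq:cells}
\Big(\int_O|h-h_*|\Big)^2\lesssim\big(m(O)+\rho_*(O)\big)\int_Oe\,.
\end{equation}
If $Q$ is heavy then $m(Q^*)\geqslant2\rho_*(Q^*)$, and \eqref{eq:cells} gives $m(Q^*)\lesssim\int_{Q^*}e$. Hence the fraction of particles lying in heavy cubes of side $r$ is $\lesssim\int e$. For these particles $|G_{r,i}|\lesssim r^3$, so they contribute $\lesssim r^6\,\E\int e$ to $\|G_r\|^2$.

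Suppose that $x_i$ lies in a light cube $Q$. Let $\eta_Q\leqslant r^{5/2}$ be the mass of the particles of $Q^*$ which lie in heavy cubes of side $r$. Replacing $\bm$ by $h-h_*$ and using \eqref{eq:cells},
\[
|G_{r,i}|^2\lesssim\Big(\int_{Q^*}|h-h_*|+\eta_Q+\frac\ell r+\frac1N\Big)^2\lesssim r^{5/2}\Big(\int_{Q^*}e+\eta_Q\Big)+r^5\delta\,.
\]
Multiply by $m(Q)\leqslant r^{5/2}$ and sum over $Q$. As $\sum_Q\eta_Q\lesssim\int e$, the first claim follows.

In the same way, the double integral is $\lesssim\sum_Q(\int_Q|h-h_*|)^2+\ell/r+1/N$, the sum running over all dyadic cubes of side $r$. A light cube contributes $\lesssim r^{5/2}\int_Qe$ and a heavy one $\lesssim m(Q^*)^2$, while $\ell/r+1/N\lesssim r^{5/2}\delta$.
\end{proof}

Let $f$ be one of $\na k$, $\na w$, $\na^2w$. By \eqref{eq:deck} and \eqref{eq:decw}, $f=f^a+\sum_{r\leqslant a}r^{-p}\psi(\cdot/r)$, with $f^a$ smooth and $p=2,0,1$ respectively. We split accordingly
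\[
f_i:=\frac1N\sum_{j\neq i}f(z_{ij})-f*\rho_*(x_i)=f_i^{\rm long}+f_i^{\rm light}+f_i^{\rm heavy}\,.
\]
Here $f_i^{\rm long}=f^a*\bm(x_i)-f^a(0)/N$, $f_i^{\rm light}=\sum_{r\leqslant a}r^{-p}G_{r,i}$, and $f^{\rm heavy}_i$ collects the heavy pairs. Summing Lemma~\ref{lem:light} over the scales gives
\begin{equation}\label{eq:fields}
\|f^{\rm long}\|^2\leqslant C_a(\sL+\delta)\,,\qquad\|f^{\rm light}\|^2\lesssim a\sH+\delta\,.
\end{equation}
Similarly, if $f$ is $k$ or a partial derivative of $w$, and $F$ is smooth,
\begin{equation}\label{eq:quadratic}
\E\Big|\iint_{y\neq y'}F(y)f(y-y')\,\bm(\mathrm dy)\bm(\mathrm dy')\Big|\lesssim a\sH+\sE_a+C_a(\sL+\delta)\,.
\end{equation}
In particular this bounds $\E|\cE|$.

\subsection{Weak equilibria}

Let $m$ now be any probability measure on $\T$ with finite energy, meaning that $\iint|y-y'|^{-1}\dd m\dd m<\infty$. For a smooth vector field $\zeta$ on $\T$, set
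\[
\cR(m,\zeta)=\int(\na V\cdot\zeta-\dv\zeta)\dd m+\frac\lambda2\iint\na k(y-y')\cdot\big(\zeta(y)-\zeta(y')\big)\dd m\dd m\,.
\]

\begin{lemma}\label{lem:unique}
If $m$ has finite energy and $\cR(m,\zeta)=0$ for all smooth $\zeta$, then $m=\rho_*$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $m$.

\emph{Step 1.} Fix $y_0\in\T$ and take
\[
\zeta(y)=-\theta\Big(\frac{y-y_0}{2r}\Big)\frac{y-y_0}{\sqrt{\varepsilon^2+|y-y_0|^2}}\,.
\]
The symmetric part of $\na\zeta$ is at most $C/r$, uniformly in $\varepsilon$. Split $k$ by \eqref{eq:deck} at scale $r$. The short-range part of the interaction term is then at least $-(C/r)\iint_{B(y_0,3r)^2}|y-y'|^{-1}\dd m\dd m$. Letting $\varepsilon\to0$ in $\cR(m,\zeta)=0$, we get
\[
\int_{B(y_0,r)}\frac{m(\mathrm dy)}{|y-y_0|}\lesssim m(B(y_0,2r))\Big(\frac1r+\|\na k^r*m\|_\infty\Big)+\frac1r\iint_{B(y_0,3r)^2}\frac{\mathrm dm\dd m}{|y-y'|}\,.
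\]
For $r=a_0$, this shows that $\int|y-y_0|^{-1}m(\mathrm dy)$ is bounded uniformly in $y_0$. Since $|\na k^r(z)|\lesssim1/(r|z|)$, the right-hand side is therefore $\lesssim m(B(y_0,3r))/r$ for every $r$.

We conclude by hole filling. The function $\alpha(r)=\int_0^rm(B(y_0,u))u^{-2}\dd u$ is bounded and satisfies $\alpha(r)\leqslant C(\alpha(4r)-\alpha(r))$. Hence $\alpha(r)\lesssim r^\beta$ for some $\beta>0$, and so
\begin{equation}\label{eq:holder}
\sup_{y_0}\int_{B(y_0,r)}\frac{m(\mathrm dy)}{|y-y_0|}\lesssim r^\beta\,.
\end{equation}

\emph{Step 2.} Take $\zeta=\na k^r*m$ and let $I_r=\iint g_r(y-y')\dd m\dd m=\|\varphi_r*m\|_{L^2}^2$. Splitting $k$ at scale $r$ and using \eqref{eq:holder} for the short-range part,
\[
I_r-1+\int\big(\na V\cdot\zeta+\lambda|\zeta|^2\big)\dd m\lesssim r^\beta\int\sup_{B(y,r)}|\na\zeta|\;m(\mathrm dy)\lesssim r^\beta\iint\frac{\mathrm dm\dd m}{\max(r,|y-y'|)^3}\,.
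\]
Partition $\T$ into cubes $P$ of side $r/8$. By Schur's test, the last integral is $\lesssim\ln(1/r)\,r^{-3}\sum_Pm(P)^2\lesssim\ln(1/r)I_r$. Thus $I_r$ stays bounded as $r\to0$, and $m$ has a density $\sigma\in L^2$.

It follows that $k*\sigma$ is continuous and $\na k*\sigma\in L^6$. The equation now reads $\na\sigma=-\sigma\na(V+\lambda k*\sigma)$ in $L^{3/2}$, so that $\sigma\propto e^{-V-\lambda k*\sigma}$. Consequently
\[
\int(\sigma-\rho_*)\ln(\sigma/\rho_*)=-\lambda\int(\sigma-\rho_*)\,k*(\sigma-\rho_*)\leqslant0\,,
\]
which forces $\sigma=\rho_*$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Until the end of Section~\ref{sec:low}, $\nu$, $B$ and $b$ satisfy \eqref{eq:virial}.

\subsection{Preliminary considerations}\label{sec:prelim}

We use two kinds of test fields: equivariant $\mathcal C^1$ fields, and gradients of symmetric semi-concave functions $\Psi$ on $\T^N$. In both cases $\Sigma$ denotes minus the symmetric part of $\na\xi$. In the second case it is understood in the sense of Alexandrov. The contribution of the heavy pairs to the force is
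\[
\mathcal T_a(\xi)=\frac1{2N^2}\sum_{r\leqslant a}\ \sum_{(i,j)\ r\text{-heavy}}\na k_r(z_{ij})\cdot(\xi_i-\xi_j)\,.
\]

\begin{lemma}\label{lem:test}
Let $\xi$ be such a field, with $\na\xi$ (or $\na^2\Psi$, as a distribution) at most $c_0$ as a quadratic form. Then $\E\mathcal T_a(\xi)\geqslant-Cc_0\sE_a$ and, for all $A\geqslant2c_0$,
\begin{multline}\label{eq:test}
\E\Big[\frac AN\ln\det\Big(I+\frac\Sigma A\Big)+\frac1N\sum_i\big(\na V_*+\lambda\na k^a*\bm\big)(x_i)\cdot\xi_i+\lambda\mathcal T_a(\xi)\Big]\\
\leqslant2A\sD+B\|\xi\|+b\|\xi\|_\infty+C\|\xi\|\sqrt{a\sH+\delta}\,.
\end{multline}
\end{lemma}

\begin{proof}
Lift $x$ to $\R^{3N}$ in such a way that $x_i-x_j=z_{ij}$, and let $x'$ be obtained by exchanging $x_i$ and $x_j$. By equivariance, the inequality $(\xi(x)-\xi(x'))\cdot(x-x')\leqslant c_0|x-x'|^2$ reads
\begin{equation}\label{eq:pair}
z_{ij}\cdot(\xi_i-\xi_j)\leqslant c_0|z_{ij}|^2\,.
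\end{equation}
By \eqref{eq:deck}, each term of $\mathcal T_a(\xi)$ is thus at least $-Cc_0/r$. This gives the first claim.

Next, \eqref{eq:virial} remains true for $\xi=\na\Psi$. Indeed, mollify $\Psi$ with a radial kernel. The gradients converge almost everywhere and boundedly, and the Hessians converge almost everywhere. The term $v\cdot\Sigma v$ is at least $-c_0|v|^2$. By \eqref{eq:pair}, the force term is at least $-C_{N,\Psi}\sum_{i\neq j}|z_{ij}|^{-1}$. Both lower bounds are integrable, so Fatou's lemma applies.

The entropy inequality, applied conditionally on $x$ to the function $-v\cdot\Sigma v/(2A)$, gives
\[
\E[v\cdot\Sigma v]\geqslant A\,\E\ln\det(I+\Sigma/A)-2AN\sD\,.
\]
Finally, $\na_iU=\na V_*(x_i)+\lambda(\na k)_i$. Split $(\na k)_i$ into its three parts, note that $\na k^a(0)=0$, and bound the light part by \eqref{eq:fields}.
\end{proof}

\subsection{The transport field}

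\begin{proposition}\label{prop:OT}
For every $A\geqslant4$ there exists $a(A)\leqslant a_0/64$, depending only on $A$, $V$ and $\lambda$, such that
\[
\sH+A\,\sM_{a(A)}\lesssim\sE+\sL+A\sG\,.
\]
\end{proposition}

\begin{proof}
By \cite{McCann} and \cite[Theorem 4.2]{CMS}, the optimal map from $\rho$ to $\rho_*^{\otimes N}$ is unique and has the form $y=x-\na\Psi(x)$, with $\na^2\Psi\leqslant I$. Moreover $J=I-\na^2\Psi$ satisfies
\begin{equation}\label{eq:MA}
\rho(x)=\rho_*^{\otimes N}(y)\det J\qquad\rho\text{-almost everywhere.}
\end{equation}
By uniqueness, averaging $\Psi$ over permutations does not change the map, so we may take $\Psi$ symmetric. Let $\xi=\na\Psi$, so that $\|\xi\|_\infty\leqslant1$ and $\Sigma=J-I$. Denoting by $e_1,\dots,e_{3N}$ the eigenvalues of $J$, set
\[
\Gamma=\sum_n\ln_+(e_n/A^2)\,.
\]

\emph{Step 1: a bound on $\sH$ and $\Gamma$.} For $e>0$ and $A\geqslant4$,
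\[
A\ln\Big(1+\frac{e-1}A\Big)\geqslant\ln e+\frac A2\ln_+\frac e{A^2}\,.
\]
For $e\leqslant A^2$ this is the concavity of the logarithm. For $e>A^2$, the left-hand side is at least $A\ln(e/A)$, and $\frac A2\ln(e/A)\geqslant\ln e$. Besides, \eqref{eq:MA} and a Taylor expansion of $V_*$ give
\[
\E\Big[\ln\det J+\sum_i\na V_*(x_i)\cdot\xi_i\Big]\geqslant N\sH-CN\|\xi\|^2\,.
\]
Lemma~\ref{lem:test} and \eqref{eq:fields} therefore yield, for every $a$,
\[
\sH+\frac A{2N}\E\Gamma\lesssim\|\xi\|^2+a\sH+\sE+C_a(\sL+\delta)+A\sG\,.
\]

To bound $\|\xi\|^2=\mathcal W_2^2(\rho,\rho_*^{\otimes N})/N$, draw $x\sim\rho$ and $x'\sim\rho_*^{\otimes N}$ independently. Match their particles optimally, and relabel the matched pairs uniformly at random. By exchangeability this is a coupling of the two laws. Thus $\|\xi\|^2\leqslant\E\mathcal W_2^2(m,m')$, where $m'$ is the empirical measure of $x'$. Using Lemma~\ref{lem:transport} for $m$ and for $m'$, and then \eqref{eq:quadratic},
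\[
\|\xi\|^2\lesssim\E|\cE|+\delta\lesssim a\sH+\sE+C_a(\sL+\delta)\,.
\]
Fixing $a$ small enough, independently of $A$, we obtain
\begin{equation}\label{eq:step1}
\sH+\frac AN\E\Gamma\lesssim\sE+\sL+A\sG\,.
\end{equation}
It remains to prove that $\sM_{a}\lesssim\E\Gamma/N+\delta$ when $a$ is small in terms of $A$.

\emph{Step 2: a partial change of variables.} For $S\subset\{1,\dots,N\}$, let $J_S$ be the principal submatrix of $J$ associated with the particles of $S$. We claim that, for every measurable $q\geqslant0$ on $\T^S$,
\begin{equation}\label{eq:partial}
\E\Big[\frac{q(x_S)}{\det J_S}\Big]\leqslant C^{|S|}\int q\,.
\end{equation}
By \eqref{eq:MA} and Fischer's inequality $\det J\leqslant\det J_S\det J_{S^c}$, the left-hand side is at most
\[
\|\rho_*\|_\infty^{|S|}\int q(x_S)\prod_{i\notin S}\rho_*(y_i)\,\det J_{S^c}\dd x\,.
\]
If $\Psi$ is smooth, then for fixed $x_S$ the map $x_{S^c}\mapsto y_{S^c}$ is homotopic to the identity and has Jacobian determinant $\det J_{S^c}\geqslant0$. The integral is then equal to $\int q$. In general it is at most $\int q$, by mollification and Fatou's lemma. This proves \eqref{eq:partial}.

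\emph{Step 3: clusters occupy a small volume.} Fix a total order $\prec$ on the labels. Let $\vartheta(z)=\sum_{r\leqslant a_0}r^{-11/4}\mathbf 1_{|z|\leqslant9r}$, which is integrable. For $i\in S$, put
\[
p_i=\delta+\frac1N\sum_{j\in S,\ j\prec i}\vartheta(z_{ij})\,,\qquad q_S=C_0^{-|S|}\prod_{i\in S}p_i\,.
\]
Integrating the variables from last to first gives $\int q_S\leqslant C_0^{-s}(\delta+Cs/N)^s$, where $s=|S|$. Since $\binom Ns\leqslant(eN/s)^s$, a large enough constant $C_0$ ensures that
\[
\sum_SC^{|S|}\int q_S\leqslant1+\sum_{s\geqslant1}2^{-s}\Big(1+\frac{\delta N}s\Big)^s\leqslant2e^{\delta N}\,.
\]
By interlacing of eigenvalues, $\det J_S\leqslant A^{6|S|}e^\Gamma$. Hence, for any set $S=S(x)$ depending on the configuration, \eqref{eq:partial} gives $\E[q_SA^{-6|S|}e^{-\Gamma}]\leqslant2e^{\delta N}$. By Jensen's inequality,
\begin{equation}\label{eq:coding}
\E\sum_{i\in S}\big(\ln p_i-\ln C_0-6\ln A\big)\leqslant\E\Gamma+\delta N+\ln2\,.
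\end{equation}

Let $S$ be the set of $i$ such that $x_i\in Q^*$ for some heavy cube $Q$ of side at most $a$. For $i\in S$, choose such a cube with the smallest side $r_i$. Let $n\geqslant\max(2,Nr_i^{5/2})$ be the number of particles in $Q^*$. They all belong to $S$ and are within distance $9r_i$ of $x_i$. If $t\geqslant1$ of them precede $i$, then $p_i\geqslant(t/n)r_i^{-1/4}$. If none does, we still have $p_i\geqslant\delta$.

Now average \eqref{eq:coding} over all orders $\prec$. Then $t$ is uniform on $\{0,\dots,n-1\}$. Since $n!\geqslant(n/e)^n$, the average of $\ln p_i$ is at least
\[
\frac18\ln\frac1{r_i}-1-\frac{\ln N}{40n}\geqslant\frac1{16}\ln\frac1{r_i}-2\,.
\]
For the last inequality, use $n\geqslant2$ if $r_i\leqslant N^{-1/5}$, and $n\geqslant\sqrt N$ otherwise. Choose $a=a(A)\leqslant a_0/64$ such that $\ln(1/a)\geqslant32(2+\ln C_0+6\ln A)$. We get
\[
\E\sum_{i\in S}\ln\frac1{r_i}\lesssim\E\Gamma+\delta N\,.
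\]
At each scale, a particle belongs to at most $125$ cubes $Q^*$. So the left-hand side is $\gtrsim N\sM_a$, and \eqref{eq:step1} concludes.
\end{proof}

\subsection{The Morawetz field}

\begin{proposition}\label{prop:Morawetz}
We have $\sW_{a_0/64}\lesssim\sE+\sL+\sG$.
\end{proposition}

\begin{proof}
Write $\mathsf X=\sE+\sL+\sG$, so that $\sH\lesssim\mathsf X$ by Proposition~\ref{prop:OT}. We apply Lemma~\ref{lem:test} with $a=a_0$, a fixed large $A$, and
\[
\Psi(x)=-\frac1{2N}\sum_{i\neq j}w(x_i-x_j)+\sum_iw*\rho_*(x_i)\,,\qquad\xi_i=\na_i\Psi=-(\na w)_i\,.
\]
Since $\na^2w\geqslant-C$, we have $\na^2\Psi\leqslant C$ and $\|\xi\|_\infty\leqslant C$.

\emph{Step 1: the error terms.} As $\xi_i$ is bounded,
\[
|\xi_i|^2\lesssim|(\na w)_i^{\rm long}+(\na w)_i^{\rm light}|^2+|(\na w)_i^{\rm heavy}|\,.
\]
Thus $\|\xi\|^2\lesssim\mathsf X$ by \eqref{eq:fields}. The right-hand side of \eqref{eq:test} and the term involving $k^a$ are then both $O(\mathsf X)$.

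The matrix $\Sigma$ has diagonal blocks $(\na^2w)_i$ and off-diagonal blocks $-\na^2w(z_{ij})/N$. Write $\Sigma=\Sigma'+\Sigma''$, where $\Sigma''$ collects all the contributions of heavy pairs. An $r$-heavy pair contributes a matrix of trace norm $\lesssim1/(Nr)$, so $\E\|\Sigma''\|_1\lesssim N\sE$. The diagonal blocks of $\Sigma'$ are bounded by \eqref{eq:fields}. In its off-diagonal part, the smooth kernel contributes $O(1)$ to the Frobenius norm, and the $r$-light pairs contribute $O(r^{1/4})$. Hence $\E\|\Sigma'\|_F^2\lesssim N\mathsf X$.

For $s\geqslant-A/2$, we have $s-A\ln(1+s/A)\lesssim\max_{|u|\leqslant1}(us-u^2/2)$. Summing over the eigenvalues of $\Sigma$, and denoting by $|Y|$ the operator norm,
\[
\tr\Sigma-A\ln\det\Big(I+\frac\Sigma A\Big)\lesssim\max_{|Y|\leqslant1}\Big(\tr(Y\Sigma)-\frac12\|Y\|_F^2\Big)\leqslant\frac12\|\Sigma'\|_F^2+\|\Sigma''\|_1\,.
\]
Finally,
\[
\frac1N\Big(\tr\Sigma+\sum_i\na V_*(x_i)\cdot\xi_i\Big)=\iint_{y\neq y'}\big[\Delta w(y-y')-\na V_*(y)\cdot\na w(y-y')\big]m(\mathrm dy)\bm(\mathrm dy')\,.
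\]
For each $y'$, the bracket has zero integral against $\rho_*(\mathrm dy)$. We can thus replace $m$ by $\bm$, and \eqref{eq:quadratic} bounds the expectation by $C\mathsf X$ in absolute value. Altogether, \eqref{eq:test} gives
\begin{equation}\label{eq:Tbound}
\E\mathcal T_{a_0}(\xi)\lesssim\mathsf X\,.
\end{equation}

\emph{Step 2: the three-body term.} Let $0<|z_{ij}|\leqslant a_0$ and $\hat z_{ij}=z_{ij}/|z_{ij}|$. With the convention $\na w(0)=0$,
\[
\hat z_{ij}\cdot(\xi_j-\xi_i)\geqslant\frac1N\sum_l\hat z_{ij}\cdot\big(\na w(z_{il})-\na w(z_{jl})\big)-C|z_{ij}|\,.
\]
Each term of the sum is at least $-C|z_{ij}|$, by semi-convexity of $w$. Suppose that $|z_{il}|,|z_{jl}|\leqslant|z_{ij}|$. If $l\notin\{i,j\}$, the angle at $x_l$ of the triangle is at least $\pi/3$, so
\[
\hat z_{ij}\cdot(\hat z_{il}-\hat z_{jl})=\frac{|z_{il}|+|z_{jl}|}{|z_{ij}|}\,(1-\hat z_{il}\cdot\hat z_{jl})\geqslant\frac12\,.
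\]
The corresponding term is thus at least $1/2-C|z_{ij}|$, and this also holds for $l\in\{i,j\}$.

Call $(i,j,l)$ a \emph{triangle} if $i\neq j$ and $|z_{il}|,|z_{jl}|\leqslant|z_{ij}|<a_0/2$. Its \emph{scale} is the dyadic $r'$ such that $r'/4\leqslant|z_{ij}|<r'/2$. Call it \emph{good} if $(i,j)$ is $r'$-heavy. By \eqref{eq:deck} and \eqref{eq:Tbound},
\begin{equation}\label{eq:good}
\E\Big[\frac1{N^3}\sum_{\text{good triangles}}\frac1{|z_{ij}|^2}\Big]\lesssim\E\mathcal T_{a_0}(\xi)+C\sE\lesssim\mathsf X\,.
\end{equation}

Let $Q$ be a heavy cube of side $r\leqslant a_0/64$. As $Q^*$ contains at least two particles, it contains $\gtrsim N^3m(Q^*)^3$ triangles, all of scale $r'\leqslant36r$. For given $i$ and $r'$, there are at most $N^2r'^5$ triangles $(i,j,l)$ of scale $r'$ which are not good. Indeed, $x_i$ then lies in a light cube $Q'$ of side $r'$, and $x_j,x_l\in Q'^*$. Therefore
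\[
\frac{m(Q^*)^3}{r^2}\lesssim\frac{\#\{\text{good triangles in }Q^*\}}{N^3r^2}+m(Q^*)r^3\,,
\]
and the last term is at most $m(Q^*)^2/r$. For a fixed triangle, the sum of $r_Q^{-2}$ over the cubes $Q$ such that $Q^*$ contains it is $\lesssim|z_{ij}|^{-2}$. Summing over $Q$ and using \eqref{eq:good} concludes.
\end{proof}

The two propositions and the first part of \eqref{eq:CS} give
\[
\sE_{a(A)}\lesssim A^{-1/2}(\sE+\sL+A\sG)\,.
\]
By the second part of \eqref{eq:CS}, with a fixed large $A$, the finite quantity $\sE$ can be absorbed. We conclude that
\begin{equation}\label{eq:reduction}
\sH+\sE\lesssim\sL+\sG\,,\qquad\sE_{a(A)}\lesssim A^{-1/2}(\sL+A\sG)\quad\text{for all }A\geqslant4\,.
\end{equation}

\subsection{The macroscopic modes}\label{sec:low}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:split}, \eqref{eq:quadratic} and \eqref{eq:reduction}, it suffices to prove that $\sL\lesssim\sG$. Suppose this fails. Then there is a sequence of data $(N,\nu,B,b)$, whose index we omit, along which $\sG/\sL\to0$. As $\sL$ is bounded, $N\to\infty$. By \eqref{eq:reduction},
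\begin{equation}\label{eq:UI}
\sH+\sE\lesssim\sL\,,\qquad\lim_{a\to0}\limsup\frac{\sE_a}\sL=0\,.
\end{equation}
Consider the probability measures
\[
\mathbb M_N(\mathrm dm)=\sL^{-1}|\bm|_*^2\,\mathrm{Law}(m)(\mathrm dm)
\]
on the compact space of probability measures on $\T$. Along a subsequence, they converge weakly to some $\mathbb M$.

\emph{Step 1: the limiting balance.} Let $\zeta$ be a smooth vector field. Let $\Theta(m)$ be a cylinder function, that is, a smooth function of finitely many Fourier coefficients of $m$, with $\Theta(\rho_*)=0$. The field $\xi_i=\Theta(m)\zeta(x_i)$ is equivariant and bounded, and $\|\xi\|^2\lesssim\sL$. Its Jacobian matrix is the sum of the block diagonal matrix $(\Theta\na\zeta(x_i))_i$ and of a matrix with entries $O(1/N)$. Hence $\Sigma$ is bounded in operator norm, and
\[
\tr\Sigma=-N\Theta\int\dv\zeta\dd m+O(1)\,,\qquad\|\Sigma\|_F^2\lesssim N\Theta^2+1\,.
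\]
Define the weakly continuous function
\[
\cR_a(m,\zeta)=\int\big(\na V_*\cdot\zeta-\dv\zeta+\lambda\,\zeta\cdot\na k^a*\bm\big)\dd m\,.
\]
For large $A$ we have $A\ln\det(I+\Sigma/A)\geqslant\tr\Sigma-\|\Sigma\|_F^2/A$. Lemma~\ref{lem:test}, applied to $\pm\xi$, then gives
\[
\big|\E[\Theta\,\cR_a(m,\zeta)]\big|\lesssim\frac\sL A+A\sG+\sE_a+\sqrt\sL\,\sqrt{a\sH+\sG}\,.
\]
Divide by $\sL$, pass to the limit along the sequence, and let $A\to\infty$. By \eqref{eq:UI},
\begin{equation}\label{eq:balance}
\lim_{a\to0}\limsup\frac{|\E[\Theta\,\cR_a(m,\zeta)]|}\sL=0\,.
\end{equation}

\emph{Step 2: $\mathbb M=\delta_{\rho_*}$.} Let $e_a(m)=\sum_{a\leqslant r\leqslant a_0}\iint k_r\dd m\dd m$, which is weakly continuous. Separating the heavy pairs, the light pairs and the diagonal,
\[
\int e_a\dd\mathbb M_N\lesssim\frac\sE\sL+1+\frac1{Na}\,.
\]
So $\int e_a\dd\mathbb M$ is bounded uniformly in $a$. By monotone convergence, the energy $\iint|y-y'|^{-1}\dd m\dd m$ is $\mathbb M$-integrable. Up to a constant it dominates $|\cR_a(m,\zeta)|$, and $\cR_a(m,\zeta)\to\cR(m,\zeta)$ whenever it is finite.

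If $\Theta$ vanishes near $\rho_*$, then $\Theta\cR_a|\bm|_*^{-2}$ is continuous. Hence \eqref{eq:balance} yields
\[
\int\Theta(m)\,\cR(m,\zeta)\,|\bm|_*^{-2}\,\mathbb M(\mathrm dm)=0\,.
\]
We may multiply $\Theta$ by any cylinder function, and these are dense in the continuous functions. It follows that $\cR(m,\zeta)=0$ for $\mathbb M$-almost every $m\neq\rho_*$. Taking $\zeta$ in a countable set which is dense in $\mathcal C^1$, Lemma~\ref{lem:unique} shows that $\mathbb M=\delta_{\rho_*}$. In particular,
\begin{equation}\label{eq:cubic}
\E|\bm|_*^3=o(\sL)\,.
\end{equation}

\emph{Step 3: linearization.} Let $\phi$ be a real trigonometric polynomial. On $L^2(\rho_*)$ modulo constants, represented by functions of zero mean, the operator $u\mapsto u+\lambda k*(\rho_*u)$ is bounded, symmetric and at least the identity. Hence there is $u$, smooth by elliptic regularity, such that $\int u\rho_*=0$ and $u+\lambda k*(\rho_*u)-\phi$ is constant. Choose a smooth $\zeta$ with $-\dv(\rho_*\zeta)=\rho_*u$, that is, $\na V_*\cdot\zeta-\dv\zeta=u$. Then
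\[
\cR_a(m,\zeta)=\int\big(u+\lambda k^a*(\rho_*u)\big)\dd\bm+\lambda\int\zeta\cdot\na k^a*\bm\dd\bm\,.
\]
With $\Theta=\int\phi\dd\bm$, this gives $|\cR_a(m,\zeta)-\Theta|\leqslant\varepsilon_a|\bm|_*+C_a|\bm|_*^2$, where $\varepsilon_a\to0$ as $a\to0$. By \eqref{eq:balance} and \eqref{eq:cubic}, $\E\Theta^2=o(\sL)$. Thus $\E|\widehat\bm(p)|^2=o(\sL)$ for each $p$.

On the other hand, $\sqrt N\,\widehat\bm(p)$ is sub-Gaussian under $\rho_*^{\otimes N}$, uniformly in $p$ and $N$, by Hoeffding's inequality. The entropy inequality then gives $\E|\widehat\bm(p)|^2\lesssim\sH+1/N\lesssim\sL$, uniformly in $p$. Since $\sum_p|p|^{-4}<\infty$, dominated convergence gives $\sL=o(\sL)$, a contradiction.
\end{proof}

\subsection{From the functional inequality to the dynamics}\label{sec:dynamics}

For any law $\nu$, the squared norm of the conditional mean of $v$ given $x$ is at most twice the conditional entropy of $v$. Hence
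\begin{equation}\label{eq:current}
\frac1N|\E[v\cdot\xi]|\leqslant\sqrt{2\sD}\,\|\xi\|\,.
\end{equation}
For the three dynamics, the mean energy is locally bounded in time. So is $\mathcal V(\xi)$ for an equivariant $\mathcal C^1$ field, which justifies the differentiations below.

\begin{proof}[Proof of Theorem~\ref{thm:HMC}]
Let $\nu_t$ be the image of $\rho_0\otimes\cG^{\otimes N}$ by the flow \eqref{eq:HD} at time $t$, and let $\nu=\int_0^\infty\tau^{-1}e^{-t/\tau}\nu_t\dd t$. The position marginal of $\nu$ is $\rho_0\mathcal P$. Write $e_n=\Ent(\rho_0\mathcal P^n|\pi_N)/N$. By the chain rule for the entropy, convexity, and the invariance of $\mu_N$,
\[
e_1+\sD(\nu)=\frac1N\Ent(\nu|\mu_N)\leqslant e_0\,.
\]
Since $v\cdot\xi$ has mean zero under $\nu_0$, an integration by parts in time gives $\mathcal V(\xi)=-\E[v\cdot\xi]/(N\tau)$ under $\nu$. By \eqref{eq:current}, condition \eqref{eq:virial} holds with $B^2=2\sD(\nu)/\tau^2$ and $b=0$. Theorem~\ref{thm:main} gives
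\[
e_1\leqslant C(1+\tau^{-2})(e_0-e_1)+C\delta\,.
\]
In other words, $e_1-C\delta\leqslant(1+[C(1+\tau^{-2})]^{-1})^{-1}(e_0-C\delta)$. It remains to iterate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Write $e(t)=\Ent(\nu_t|\mu_N)/N$. Both processes satisfy the H-theorem
\begin{equation}\label{eq:dissipation}
e(t)+\gamma\int_s^t\sD(\nu_u)\dd u\leqslant e(s)\,,\qquad s\leqslant t\,.
\end{equation}
For Andersen's thermostat, condition on the times and labels of the refreshments after time $s$. The flow preserves the entropy. A refreshment of $v_i$ lowers it by the conditional entropy of $v_i$ given all the other variables. Both entropies are convex in the law, and the sum over $i$ of the conditional ones is at least $N\sD$ by tensorization. This gives \eqref{eq:dissipation}.

For the Langevin diffusion with a smooth potential, \eqref{eq:dissipation} follows from the classical dissipation formula and the Gaussian log-Sobolev inequality. To cover our case, truncate $U$ smoothly above a level which goes to infinity. The laws converge, since the generator applied to the energy is at most $3\gamma N$, which excludes explosion. The initial entropies converge, and the other terms are lower semicontinuous.

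Let $\chi(t)=30t^2(1-t)^2$ on $[0,1]$, which is a probability density with $\chi'^2\lesssim\chi$. Fix $s\geqslant0$ and let $\nu=\int_0^1\chi(t)\nu_{s+t}\dd t$. For both processes, the derivative of $\E_{\nu_t}[v\cdot\xi]$ is $\E_{\nu_t}[v\cdot(\na\xi)v-\na U\cdot\xi-\gamma v\cdot\xi]$. Therefore, under $\nu$,
\begin{equation}\label{eq:window}
\mathcal V(\xi)=\frac1N\int_0^1(\chi'-\gamma\chi)(t)\,\E_{\nu_{s+t}}[v\cdot\xi]\dd t\lesssim(1+\gamma)\Big(\int_s^{s+1}\sD(\nu_u)\dd u\Big)^{1/2}\|\xi\|\,,
\end{equation}
by \eqref{eq:current} and the Cauchy--Schwarz inequality. As $\sD$ is convex, Theorem~\ref{thm:main} and \eqref{eq:dissipation} give
\[
\frac1N\Ent(\nu|\mu_N)\lesssim(\gamma+\gamma^{-1})\big(e(s)-e(s+1)\big)+\delta\,.
\]

It remains to compare $\nu$ with $\nu_{s+1}$. We have
\[
Ne(s+1)\leqslant\int_0^1\chi(t)\Ent(\nu_{s+t}|\mu_N)\dd t=\Ent(\nu|\mu_N)+\int_0^1\chi(t)\Ent(\nu_{s+t}|\nu)\dd t\,.
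\]
By the Markov property, $t\mapsto\chi(t)\nu_{s+t}$ is Lipschitz in $L^1$, with constant $\lesssim1+K$, and it vanishes at $t=0$. Let $\Xi$ be the supremum, over dyadic partitions of $[0,1]$, of its pointwise variation. Then $\int\Xi\lesssim1+K$, and for each $t$ we have $\chi(t)\nu_{s+t}\leqslant\Xi$ almost everywhere. Using $\int\chi\ln\chi\geqslant0$ and Jensen's inequality,
\[
\int_0^1\chi(t)\Ent(\nu_{s+t}|\nu)\dd t\leqslant\int\nu\ln\frac\Xi\nu\leqslant C+\ln(1+K)\,.
\]
We have obtained
\[
e(s+1)\leqslant C(\gamma+\gamma^{-1})\big(e(s)-e(s+1)\big)+C\delta+\frac{\ln(1+K)}N\,.
\]
Iterating as in the previous proof, and using that $e$ is non-increasing, gives the result.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Generation of chaos}

Let $\nu^{(n)}$ be the law of $n\leqslant N$ particles under $\nu$. By \eqref{eq:split}, Lemma~\ref{lem:transport} and the superadditivity of the entropy with respect to a product measure,
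\[
\frac1n\Ent\big(\nu^{(n)}\big|(\rho_*\otimes\cG)^{\otimes n}\big)+\E\mathcal W_2^2(m,\rho_*)\lesssim\frac1N\Ent(\nu|\mu_N)+N^{-2/3}\,.
\]
Suppose that the initial entropy is $O(N)$, and fix $\tau$. By Theorem~\ref{thm:HMC}, after $O(\ln N)$ transitions of HMC the positions of any $o(N^{1/40})$ particles are asymptotically independent with law $\rho_*$, in total variation. Theorem~\ref{thm:cont} gives the same in phase space after a time $O(\ln N)$, when $\gamma$ is fixed and $\ln K\lesssim N^{39/40}$. The initial law need not be chaotic. For first-order systems, this is called generation of chaos in \cite{RS}.

\subsection{The mean-field equations}\label{sec:PDE}

\begin{proof}[Proof of Theorem~\ref{thm:PDE}]
Fix $s$ with $s+1<t_*$. We apply Theorem~\ref{thm:main} to
\[
\nu^N=\int_0^1\chi(t)f_{s+t}^{\otimes N}\dd t\,,
\]
and let $N\to\infty$. By \eqref{eq:Htheorem}, the entropy and the kinetic and Coulomb energies of $f_t$ are bounded, so $\nu^N$ satisfies Assumption~\ref{hyp}. By the Hardy--Littlewood--Sobolev inequality, $\iint|y-y'|^{-2}\sigma_t(y)\sigma_t(y')\lesssim\|\sigma_t\|_{L^{3/2}}^2$, which is locally integrable in time.

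We can thus test \eqref{eq:PDE} against smooth functions $\phi(x)$ and $v\cdot\zeta(x)$. The product rule gives the derivative of the mean of $v\cdot\xi$ under $f_t^{\otimes N}$, first for trigonometric polynomials $\xi$ and then, by density, for $\mathcal C^1$ fields. It is the same as for the particle systems, except that $\na_iU$ is replaced by $\na(V+\lambda k*\sigma_t)(x_i)$. Arguing as in \eqref{eq:window}, we see that $\nu^N$ satisfies \eqref{eq:virial} with
\[
B^2\lesssim(1+\gamma^2)\int_s^{s+1}\sD(f_u)\dd u\,,\qquad b\lesssim\int_s^{s+1}\E_{\sigma_u^{\otimes N}}\Big|\frac1N\sum_{j\geqslant2}\na k(z_{1j})-\na k*\sigma_u(x_1)\Big|\dd u\,.
\]
By the law of large numbers in $L^1$ and dominated convergence, $b\to0$. By convexity, $\sD(\nu^N)\lesssim\int_s^{s+1}\sD(f_u)\dd u$.

Next, we claim that
\[
\liminf_{N\to\infty}\frac1N\Ent(\nu^N|\mu_N)\geqslant\int_0^1\chi(t)\mathcal F(f_{s+t})\dd t\,.
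\]
In \eqref{eq:split}, the term $\frac\lambda2\E\cE$ converges to the average of the Coulomb part of $\mathcal F$, by direct computation. For $\sH+\sD$, apply the argument of \eqref{eq:types} to a fixed finite partition of $\T\times\R^3$, with reference law $\rho_*\otimes\cG$. By the law of large numbers, $\liminf(\sH+\sD)$ is at least the average over $t$ of the relative entropy of $f_{s+t}$ on this partition. Refining the partition proves the claim.

Since $\mathcal F(f_t)$ is non-increasing, Theorem~\ref{thm:main} and \eqref{eq:Htheorem} yield
\[
\mathcal F(f_{s+1})\leqslant C(\gamma+\gamma^{-1})\big(\mathcal F(f_s)-\mathcal F(f_{s+1})\big)\,,
\]
with no additive error. Iterating concludes the proof.
\end{proof}

\end{document}
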